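\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{palatino,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title[Failure of semiadditivity]{Lipschitz harmonic capacity is not semiadditive in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\dr}{\mathfrak{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
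\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\begin{abstract}
We show that the semiadditivity theorem of Tolsa and Volberg fails for Lipschitz harmonic capacity in the Heisenberg group, and in every non-commutative Carnot group. In Heisenberg groups, the class of removable sets is not bi-Lipschitz invariant either. On the positive side, we prove that the capacity is always comparable to its version defined with positive measures.

The arguments also apply to the heat equation. The Lipschitz caloric capacity is comparable to its positive version, it is not semiadditive, and the heat equation and its adjoint have different removable sets. This gives negative answers to two questions of Mateu, Prat and Tolsa.
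\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns removable singularities of Lipschitz solutions to two equations whose Riesz kernels are not antisymmetric. The first is the sub-Laplace equation in a Heisenberg group $\He^n$, or in a more general Carnot group. The second is the heat equation in the parabolic space $\R^n\times\R$. We keep the discussion informal for now; precise definitions are collected in Section \ref{s:defs}.

Write $\G$ for the ambient space, $Q\geq 3$ for its Hausdorff dimension, $\calL$ for the operator, and $\Gamma$ for its fundamental solution. A compact set $E\subset\G$ is \emph{removable} if, for every open $\Omega\supset E$, the Lipschitz functions on $\Omega$ which solve $\calL u=0$ in $\Omega\setminus E$ solve it in all of $\Omega$. Non-removability is measured by the capacity
\begin{equation}\label{kappa}
\kappa(E):=\sup\{|\langle\nu,1\rangle| : \spt\nu\subset E\text{ and }\nu\ast\Gamma\text{ is $1$-Lipschitz}\},
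\end{equation}
where $\nu$ ranges over real distributions. A more accessible quantity, $\kappa_+(E)$, is obtained by allowing only positive measures $\nu$ which satisfy a growth condition and have bounded \emph{Riesz transform}
\begin{displaymath}
\calR\nu(p)=\int K(q^{-1}\cdot p)\,d\nu(q),\qquad K=\nabla\Gamma.
\end{displaymath}
Here $\nabla$ is the horizontal, or spatial, gradient.

For the Laplacian in $\R^n$, where the capacity goes back to Paramonov (see \cite{MP}), three structural theorems are known:
\begin{itemize}
\item[(I)] $\kappa$ is comparable to $\kappa_+$;
\item[(II)] $\kappa$ is \emph{semiadditive}: $\kappa(E_1\cup E_2)\leq C[\kappa(E_1)+\kappa(E_2)]$;
\item[(III)] bi-Lipschitz images of removable sets are removable.
\end{itemize}
Tolsa \cite{T1,T2} proved them in the plane, in his solution to the problems of Painlev\'e and Vitushkin on analytic capacity. In higher dimensions, (I) and (II) are due to Volberg \cite{V}, and (III) to D\k{a}browski and Tolsa \cite{DT}. The proofs rely on the oddness of $K$, which turns a bound for $\calR\nu$ into a bound for the adjoint $\calR^{\ast}\nu$, and so makes $T1$ and $Tb$ theorems available.

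In Heisenberg groups, the study of removable sets was started by Chousionis and Mattila \cite{CM}, who identified $Q-1$ as the critical dimension. Chousionis, Magnani and Tyson \cite{CMT} extended this to Carnot groups, and Boone \cite{Bo} recently showed that the removable sets there are the null sets of Lipschitz harmonic capacity. Chousionis, F\"assler and Orponen \cite{CFO} proved that $\calR$ is $L^2$ bounded on compactly supported intrinsic $C^{1,\alpha}$ graphs in $\He^1$, and deduced that these graphs are non-removable. The $L^2$ bound was extended to further graphs in \cite{FO}, but it fails on some intrinsic Lipschitz graphs, by work of Chousionis, Li and Young \cite{CLY}.

The parabolic theory is due to Mateu, Prat and Tolsa \cite{MPT}. They introduced the Lipschitz caloric capacity $\gamma_\Theta$, its positive version $\gamma_{\Theta,+}$, and a third capacity $\tilde\gamma_{\Theta,+}$, in which both $\calR\nu$ and $\calR^\ast\nu$ are required to be bounded. Pointing to the missing antisymmetry as the main obstacle, they raised two questions. Do $\gamma_\Theta$ and $\tilde\gamma_{\Theta,+}$ have the same null sets? Do the heat equation and its adjoint have the same removable sets? For capacities defined by \emph{bounded} potentials of fractional heat equations, positive results of types (I) and (II) can be found in \cite{HMP,Frac}. To our knowledge, (I) and (II) were undecided for $\gamma_\Theta$, and (I)--(III) were undecided in every non-commutative Carnot group.

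Our main result says that (II) is \textbf{false} in all these settings.

\begin{thm}\label{main}
Let $\G$ be a non-commutative Carnot group, or a parabolic space. There exist a non-removable compact set $E\subset\G$ and a Borel set $Z\subset E$ with $\calH^{Q-1}(Z)=0$ such that every compact subset of $E\setminus Z$ is removable. Moreover $\kappa(E)>0$, but for every $\ve>0$ there are compact sets $E_1,E_2$ with
\begin{displaymath}
E=E_1\cup E_2\quad\text{and}\quad\kappa(E_1)+\kappa(E_2)<\ve.
\end{displaymath}
\end{thm}

In Heisenberg groups, (III) fails as well. So Painlev\'e's problem has no bi-Lipschitz invariant solution there.

\begin{thm}\label{mainBilip}
For every $n\geq1$ and $L>1$, there exist a non-removable compact set $E\subset\He^n$ and an $L$-bi-Lipschitz homeomorphism $\Phi\colon\He^n\to\He^n$ such that $\Phi(E)$ is removable.
\end{thm}

In contrast, (I) does not need antisymmetry.

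\begin{thm}\label{mainPos}
Let $\G$ be a Carnot group with $Q\geq3$, or a parabolic space. Then $\kappa(E)\sim\kappa_+(E)$ for all compact sets $E\subset\G$, and $E$ is removable if and only if $\kappa_+(E)=0$.
\end{thm}

We record two consequences. The second one answers both questions from \cite{MPT}.

\begin{cor}\label{cor1}
In a Carnot group with $Q\geq3$, the capacity $\kappa$ is semiadditive if and only if the group is commutative.
\end{cor}

\begin{cor}\label{cor2}
In $\R^n\times\R$, $n\geq1$, the capacities $\gamma_\Theta$ and $\gamma_{\Theta,+}$ are comparable, and they are not semiadditive. There is a compact set $E$ with $\tilde\gamma_{\Theta,+}(E)=0<\gamma_\Theta(E)$ which is removable for the adjoint heat equation, but not for the heat equation.
\end{cor}

The proofs of Theorems \ref{main} and \ref{mainBilip} use a symmetry of the kernel noted in \cite{CFO}, and resemble the argument of that paper in working scale by scale. There, the testing functions $\calR\mu$ and $\calR^\ast\mu$ are computed one scale at a time. After a left translation, each scale is replaced by a model, with a summable error, and cancellation on the model comes from the \emph{horizontal antisymmetry} $K(-x,-y,t)=-K(x,y,t)$. The models in \cite{CFO} are vertical planes, which are invariant under this reflection and contribute nothing. We use models which are not invariant. Each of them contributes a non-zero average to $\calR\mu$, and horizontal antisymmetry lets us choose the sign. Thus $\calR\mu$ behaves like a random walk whose drift we control, and we can keep it bounded. Meanwhile $\calR^\ast\mu-\calR\mu$ behaves like a martingale, and becomes large. By duality, a set on which a component of $\calR^\ast\mu$ is large and positive has small capacity.

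Some other ingredients are also borrowed. Analysing singular integrals on Cantor sets generation by generation is a standard technique, see \cite{MT}, and see \cite{JN} for a construction with widely separated scales. The control of the random walk is a Lyapunov function argument of the usual kind. Theorem \ref{mainPos} is proved by replacing a potential with its least superharmonic majorant; in Carnot groups, the Lipschitz bound for the majorant adapts a classical argument for obstacle problems, see \cite{CK}.

Section \ref{s:defs} contains the definitions and some simple lemmas. The main construction is in Section \ref{s:main}, apart from an estimate which is postponed to Section \ref{s:trees}. Section \ref{s:bilip} treats bi-Lipschitz images. Up to that point, we only work with $\kappa_+$. In Section \ref{s:rem}, we prove Theorem \ref{mainPos}, and then complete the proofs of the other results.

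\section{Definitions and preliminaries}\label{s:defs}

\subsection{The ambient groups and general notation}
Throughout, $\G$ is one of the following.
\begin{itemize}
\item[(C)] A \emph{Carnot group}, identified with its stratified Lie algebra $V_1\oplus\dots\oplus V_\iota$ through the exponential map, with $Q:=\sum i\dim V_i\geq3$. We fix an inner product on $V_1$ and an orthonormal basis $X_1,\dots,X_m$ of left-invariant vector fields. The metric $d$ is the Carnot--Carath\'eodory distance, and $\calL:=-\sum X_i^2$.
\item[(P)] A \emph{parabolic space} $\R^n\times\R$, $n\geq1$, with addition as the group law. Here $m:=n$, $X_i:=\partial_{x_i}$, $Q:=n+2$, $\calL:=\partial_t-\sum X_i^2$, and $d((x,t),(x',t')):=\max\{|x-x'|,|t-t'|^{1/2}\}$.
\end{itemize}
In both cases $\nabla:=(X_1,\dots,X_m)$, the neutral element is $\mathbf 0$, and $d(p,q)=\|q^{-1}\cdot p\|$ with $\|p\|:=d(\mathbf 0,p)$. Lebesgue measure is a bi-invariant Haar measure, and balls of radius $r$ have measure $cr^Q$. The dilation $\delta_r$ multiplies $V_i$ by $r^i$ in case (C), and $\delta_r(x,t)=(rx,r^2t)$ in case (P). Taking $r=-1$ gives an isometric automorphism
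\begin{displaymath}
\sigma:=\delta_{-1}.
\end{displaymath}

\subsubsection{Notation}
We put $s:=Q-1$. Balls $B(p,r)$ are closed, and $2B$ is the ball concentric with $B$ of twice the radius. The closed $a$-neighbourhood of $E$ is $E(a)$, and $\calH^s$ is Hausdorff measure in $(\G,d)$. The total variation of a measure $\lambda$ is $\|\lambda\|$, and its push-forward under $\tau$ is $\tau_\#\lambda$. For a positive measure $\mu$, we set
\begin{displaymath}
[\mu]_s:=\sup\{r^{-s}\mu(B(p,r)):p\in\G,\ r>0\}.
\end{displaymath}
The class of compactly supported signed measures with bounded Lebesgue density is $\calM$. Constants in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $\G$.

\subsection{Kernels and Riesz transforms}
The operator $\calL$ is hypoelliptic and has a fundamental solution $\Gamma\geq0$, which is smooth on $\G\setminus\{\mathbf 0\}$ and homogeneous of degree $2-Q$. In case (P) it is the heat kernel, extended by zero to $t\leq0$. In case (C) it is strictly positive, and $\Gamma(p^{-1})=\Gamma(p)$; see \cite[Chapter 5]{BLU}. Since $\sigma$ commutes with $\calL$, we have $\Gamma\circ\sigma=\Gamma$. Therefore the kernel $K:=\nabla\Gamma$, which is homogeneous of degree $-s$, is horizontally antisymmetric:
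\begin{equation}\label{horiz}
K\circ\sigma=-K.
\end{equation}
It satisfies $|K(z)|\lesssim\|z\|^{-s}$ and
\begin{equation}\label{CZ}
|K(w\cdot z)-K(z)|+|K(z\cdot w)-K(z)|\lesssim\frac{\|w\|}{\|z\|^{Q}},\qquad\|w\|\leq\|z\|/2.
\end{equation}
Indeed, one may assume $\|z\|=1$, and then \eqref{CZ} holds because $K$ is smooth and the Euclidean norm of $w$ is $\lesssim\|w\|$.

For a compactly supported measure $\nu$, define $U\nu(p):=\int\Gamma(q^{-1}\cdot p)\,d\nu(q)$ and
\begin{displaymath}
\calR\nu(p):=\int K(q^{-1}\cdot p)\,d\nu(q),\qquad\calR^\ast\nu(p):=\int K(p^{-1}\cdot q)\,d\nu(q).
\end{displaymath}
The kernels are locally integrable, so the integrals converge almost everywhere, and $\nabla U\nu=\calR\nu$. The potential $U\nu=\nu\ast\Gamma$ is also defined for compactly supported distributions, and $\calL U\nu=U\calL\nu=\nu$. The first components of $\calR$ and $\calR^\ast$ are $\calR_1$ and $\calR_1^\ast$, and $\calR^\sharp$ stands for either $\calR$ or $\calR^\ast$.

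If $\lambda\in\calM$, then $\calR^\sharp\lambda$ is continuous and tends to zero at infinity, so it is bounded and uniformly continuous. By Fubini's theorem,
\begin{equation}\label{fubini}
\int\calR\nu\,d\lambda=\int\calR^\ast\lambda\,d\nu\quad\text{and}\quad\int\calR^\ast\nu\,d\lambda=\int\calR\lambda\,d\nu,\qquad\lambda\in\calM.
\end{equation}

\begin{definition}
We call $\G$ \emph{reduced} if it is a parabolic space, or a Carnot group in which no non-zero vector of $V_1$ is central.
\end{definition}

Heisenberg groups are reduced. In reduced groups, the kernel is neither odd nor even:

\begin{lemma}\label{l:asym}
Let $\G$ be reduced, let $e\in\R^m$ be a unit vector, and write $K_e:=e\cdot K$. Then neither of the functions $p\mapsto K_e(p)\pm K_e(p^{-1})$ vanishes identically on $\G\setminus\{\mathbf 0\}$.
\end{lemma}

\begin{proof}
In case (P) this holds because $K_e\not\equiv0$ vanishes for $t\leq0$. In case (C), let $x_t:=\exp(t\sum e_iX_i)$. Then $\Gamma(x_t)=c|t|^{2-Q}$ with $c>0$. So $K_e(x_t)=\frac{d}{dt}\Gamma(x_t)$ is non-zero and odd in $t$, which settles the minus sign. Next, the symmetry of $\Gamma$ gives
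\begin{displaymath}
K_e(p)+K_e(p^{-1})=\tfrac{d}{dt}\Gamma(x_t^{-1}\cdot p\cdot x_t)\big|_{t=0}.
\end{displaymath}
If this vanishes for all $p\neq\mathbf 0$, then each curve $t\mapsto x_t^{-1}\cdot p\cdot x_t$ lies in a level set of $\Gamma$, and is therefore bounded. It is also polynomial in $t$, hence constant. So $x_t$ is central, a contradiction.
\end{proof}

\subsection{Capacities defined by positive measures}

\begin{definition}
A compactly supported positive measure $\nu$ is \emph{admissible} if $[\nu]_s\leq1$ and $|\calR\nu|\leq1$ Lebesgue almost everywhere. For $E$ compact, $\kappa_+(E)$ is the supremum of $\nu(E)$ over the admissible measures supported on $E$. The capacity $\kappa_+^\ast$ is defined in the same way, with $\calR^\ast$ in place of $\calR$.
\end{definition}

\begin{lemma}\label{l:basic}
Let $E$ be compact. The following statements hold for $\kappa_+$, and likewise for $\kappa_+^\ast$.
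\begin{itemize}
\item[(i)] If $E\subset\bigcup_iB(p_i,r_i)$, then $\kappa_+(E)\leq\sum_ir_i^s$.
\item[(ii)] Weak limits of admissible measures supported in a fixed compact set are admissible. Consequently, $\kappa_+(E(a))\to\kappa_+(E)$ as $a\to0$.
\item[(iii)] If $E$ is covered by countably many compact sets $F_l$ with $\kappa_+(F_l)=0$, then $\kappa_+(E)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from the growth condition. This condition passes to weak limits. So does the bound on $\calR\nu$, by \eqref{fubini} and the continuity of $\calR^\ast\lambda$ for $\lambda\in\calM$. This proves (ii).

For (iii), suppose that $\nu\neq0$ is admissible and supported on $E$. By Baire's theorem, there are an open set $O$ and an index $l$ with $\emptyset\neq O\cap\spt\nu\subset F_l$. Take $\varphi\in C_c^\infty(O)$ with $0\leq\varphi\leq1$ and $\varphi\nu\neq0$. For almost every $p$,
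\begin{displaymath}
|\calR(\varphi\nu)(p)-\varphi(p)\calR\nu(p)|\leq C_\varphi\int d(p,q)^{1-s}\,d\nu(q).
\end{displaymath}
The right hand side is bounded, since $\nu$ is finite and $[\nu]_s\leq1$. So a multiple of $\varphi\nu$ is admissible, contradicting $\kappa_+(F_l)=0$.
\end{proof}

Our other upper bounds for capacities come from duality.

\begin{lemma}\label{l:dual}
Let $E$ be a finite union of disjoint balls $B$, with radii $r_B$. Let $\lambda\in\calM$, let $e\in\R^m$ be a unit vector, and let $A>0$ and $W_B\geq0$ be numbers such that $e\cdot\calR^\ast\lambda\geq A-W_B$ on each $B$. Then
\begin{displaymath}
\kappa_+(E)\leq\frac1A\Big(\|\lambda\|+\sum_BW_Br_B^s\Big).
\end{displaymath}
The same holds with $\calR$ and $\kappa_+^\ast$ in place of $\calR^\ast$ and $\kappa_+$.
\end{lemma}

\begin{proof}
If $\nu$ is admissible and supported on $E$, then by \eqref{fubini},
\begin{displaymath}
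A\nu(E)-\sum_BW_B\,\nu(B)\leq\int e\cdot\calR^\ast\lambda\,d\nu=\int e\cdot\calR\nu\,d\lambda\leq\|\lambda\|.\qedhere
\end{displaymath}
\end{proof}

We can now state the version of Theorem \ref{main} which will be proved first.

\begin{thm}\label{mainPlus}
Let $\G$ be reduced. There exist a compact set $E$ and a Borel set $Z\subset E$ such that
\begin{displaymath}
\kappa_+(E)>0,\qquad\kappa_+^\ast(E)=0,\qquad\calH^s(Z)=0,
\end{displaymath}
and $\kappa_+(F)=0$ for all compact sets $F\subset E\setminus Z$.
\end{thm}

\subsection{Profiles}
A \emph{profile} is a probability measure $\rho\in\calM$ supported in $B(\mathbf 0,1)$. Profiles are the models mentioned in the introduction. Define
\begin{displaymath}
\dr(\rho):=\int\calR\rho\,d\rho=\int\calR^\ast\rho\,d\rho,\qquad D_\rho:=\calR_1^\ast\rho-\calR_1\rho,\qquad V(\rho):=\int D_\rho^2\,d\rho.
\end{displaymath}
We call $\dr(\rho)\in\R^m$ the \emph{drift} of $\rho$. For an antisymmetric kernel, all drifts would be zero. Note that $\int D_\rho\,d\rho=0$. From \eqref{horiz} we get $\calR^\sharp(\sigma_\#\rho)\circ\sigma=-\calR^\sharp\rho$, and hence
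\begin{equation}\label{flip}
\dr(\sigma_\#\rho)=-\dr(\rho)\quad\text{and}\quad V(\sigma_\#\rho)=V(\rho).
\end{equation}

\begin{lemma}\label{l:profiles}
Let $\G$ be reduced. There exist $c_0>0$ and a finite family $\calP$ of profiles, closed under $\sigma_\#$, such that $\dr(\rho)\neq0$ and $V(\rho)>0$ for all $\rho\in\calP$, and such that for every $S\in\R^m$ some $\rho\in\calP$ satisfies
\begin{equation}\label{steer}
S\cdot\dr(\rho)\leq-c_0|S|.
\end{equation}
\end{lemma}

\begin{proof}
First, the drifts of all profiles span $\R^m$. Otherwise they are orthogonal to a unit vector $e$, and the symmetric bilinear form
\begin{displaymath}
(\rho,\rho')\mapsto\iint[K_e(q^{-1}\cdot p)+K_e(p^{-1}\cdot q)]\,d\rho(q)\,d\rho'(p)
\end{displaymath}
vanishes whenever $\rho=\rho'$ is a profile. Considering $(\rho+\rho')/2$, we see that it vanishes for all pairs of profiles. Let $\rho$ concentrate at $\mathbf 0$, and $\rho'$ at a point $p$ with $0<\|p\|<1$. This gives $K_e(p)+K_e(p^{-1})=0$, which by homogeneity contradicts Lemma \ref{l:asym}. So we may pick profiles $\rho^1,\dots,\rho^m$ with linearly independent drifts.

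Second, $V(\rho^0)>0$ for some profile $\rho^0$. Otherwise, let $\ell$ be normalised Lebesgue measure on $B(\mathbf 0,1)$, and let $\rho$ be any profile. The continuous functions $D_\ell$ and $D_{(\ell+\rho)/2}$ vanish in the open unit ball, and hence so does $D_\rho$. Letting $\rho$ concentrate at $\mathbf 0$ contradicts Lemma \ref{l:asym} again.

The function $t\mapsto V((1-t)\rho^i+t\rho^0)$ is a polynomial, non-negative on $[0,1]$ and positive at $t=1$. It is thus positive for all small $t>0$. After this perturbation, we may assume that $V(\rho^i)>0$ for all $i$, the drifts still being independent. By \eqref{flip}, the family $\calP:=\{\rho^i,\sigma_\#\rho^i:1\leq i\leq m\}$ works.
\end{proof}

We fix one such family $\calP$ for each reduced group. For $\rho\in\calP$, put $u_\rho:=D_\rho/V(\rho)$, so that
\begin{equation}\label{u}
\int u_\rho\,d\rho=0\quad\text{and}\quad\int u_\rho D_\rho\,d\rho=1.
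\end{equation}

\section{Proof of the main theorem}\label{s:main}

Here we prove Theorem \ref{mainPlus}. The group $\G$ is assumed to be reduced in Sections \ref{s:main}--\ref{s:bilip}.

\subsection{Cantor trees}\label{ss:trees}
The construction starts from the following data:
\begin{itemize}
\item a probability measure $\mu_0\in\calM$,
\item an integer $N\geq10$, and
\item a number $0<\ve\leq N^{-3}$.
\end{itemize}
We build finite families $\calB_1,\dots,\calB_{N+1}$, each consisting of disjoint balls $B=B(p_B,r_B)$. Every ball carries a \emph{mass} $m_B>0$, a \emph{gain} $\theta_B\in[0,1]$, and a profile $\rho_B\in\calP$. We write
\begin{displaymath}
\tau_B(p):=p_B\cdot\delta_{r_B}(p),\qquad\mu_B:=m_B(\tau_B)_\#\rho_B,\qquad\mu_k:=\sum_{B\in\calB_k}\mu_B.
\end{displaymath}
The family $\calB_0$ consists of one formal element, whose measure is $\mu_0$.

Suppose that $\calB_{k-1}$ has been defined, and choose a small number $h_k>0$. For each $\hat B\in\calB_{k-1}$, take a maximal subset of $\spt\mu_{\hat B}$ with mutual distances at least $h_k$. Partition $\spt\mu_{\hat B}$ into Borel \emph{cells}, one for each chosen point and lying within distance $h_k$ of it. Discard the cells of zero $\mu_{\hat B}$ measure. Each remaining cell $C_B$, with its point $p_B$, produces a \emph{child} $B\in\calB_k$ of $\hat B$, of mass $m_B:=\mu_{\hat B}(C_B)$. At this point $\theta_B$ and $\rho_B$ may be chosen freely. The radius is then determined by
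\begin{equation}\label{radius}
m_B=(\theta_B+\ve)r_B^s.
\end{equation}
The \emph{halo} of $B$ is $H_B:=B(p_B,h_k/3)$.

Since $\mu_{k-1}$ has bounded density, $m_B\leq Ch_k^{s+1}$ with $C$ independent of $h_k$. Thus $r_B/h_k\to0$ as $h_k\to0$, uniformly in the free choices. So, if $h_k$ is small enough, we have the following properties.
\begin{itemize}
\item[(T1)] $h_k\leq\ve$ and $r_B\leq\ve h_k$. All the centres in $\calB_k$ have mutual distances at least $h_k$, so the halos of generation $k$ are disjoint. If $k\geq2$, then $H_B\subset2\hat B\subset H_{\hat B}$.
\item[(T2)] If $k\geq2$, the functions $\calR^\sharp\rho$, $\calR^\sharp(u_\rho\rho)$ and $u_\rho$, for $\rho\in\calP$, oscillate by at most $\ve$ on $\tau_{\hat B}^{-1}(B(p_B,h_k))$.
\end{itemize}
Section \ref{s:trees} imposes two more upper bounds on $h_k$. Like the ones above, they depend only on the data and on the generations before $k$. When all these bounds are respected, we call the result a \emph{Cantor tree over $\mu_0$}.

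A Cantor tree is a finite probability space. Pick $B_{N+1}\in\calB_{N+1}$ with probability equal to its mass, and let $B_k\in\calB_k$ be its ancestors. Write $\E_k$ for the conditional expectation given $B_k$, and abbreviate
\begin{displaymath}
\theta_k:=\theta_{B_k},\qquad\rho_k:=\rho_{B_k},\qquad u_k:=u_{\rho_k}.
\end{displaymath}
For $1\leq k\leq N$ and a continuous function $\varphi$, which may depend on $B_k$, let $\av{\varphi}_k$ be the $\rho_k$-average of $\varphi$ over $\tau_{B_k}^{-1}(C_{B_{k+1}})$. This average is known as soon as the cell of $B_{k+1}$ has been chosen, before its gain and profile are. By the definition of the masses,
\begin{equation}\label{mean}
\E_k\av{\varphi}_k=\int\varphi\,d\rho_k.
\end{equation}
If $\varphi,\psi\in\{u_k,D_{\rho_k},\calR_1\rho_k\}$, then (T2) also gives
\begin{equation}\label{cov}
\E_k[\av{\varphi}_k\av{\psi}_k]=\int\varphi\psi\,d\rho_k+O(\ve).
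\end{equation}

Besides $\mu_{N+1}$, we need a signed variant of it. Given $g_1\in\{0,1\}$ and $\beta\in[0,1]$, define
\begin{displaymath}
g_{k+1}:=g_k+\beta\av{u_k}_k,\qquad1\leq k\leq N.
\end{displaymath}
This is a martingale, by \eqref{u} and \eqref{mean}. Let $g_B$ be the value of $g_k$ when $B_k=B$, and set
\begin{displaymath}
\lambda_B:=m_B(\tau_B)_\#[(g_B+\beta u_{\rho_B})\rho_B],\qquad\lambda_k:=\sum_{B\in\calB_k}\lambda_B,\qquad\lambda_0:=g_1\mu_0.
\end{displaymath}
For $g_1=1$ and $\beta=0$, we simply have $\lambda_k=\mu_k$.

The next proposition says that the Riesz transforms of these measures are sums of model contributions, one from each generation.

\begin{proposition}\label{p:trees}
There is a constant $C_0=C_0(\G)\geq1$ such that every Cantor tree satisfies
\begin{equation}\label{growth}
[\mu_{N+1}]_s\leq(1+\ve)^{s(N+1)}\max\{[\mu_0]_s,C_0\}.
\end{equation}
Moreover, let $p\in\G$. If $p$ lies in no halo, then $|\calR^\sharp(\lambda_{N+1}-\lambda_0)(p)|\lesssim1/N$. Otherwise, let $H_{B_1}\supset\dots\supset H_{B_k}$ be all the halos containing $p$. Then
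\begin{equation}\label{formula}
\Big|\calR^\sharp(\lambda_{N+1}-\lambda_0)(p)-\sum_{i<k}\theta_i\av{\calR^\sharp[(g_i+\beta u_i)\rho_i]}_i\Big|\lesssim\theta_k(1+|g_k|)+\frac1N.
\end{equation}
\end{proposition}

The proof is given in Section \ref{s:trees}.

\subsection{Keeping the Riesz transform bounded}\label{ss:steer}
Fix $\mu_0$ and $0<\eta<1$. We will let $N\to\infty$, and we write
\begin{displaymath}
\theta:=N^{-1/3}.
\end{displaymath}
In particular, we assume $\theta\leq\eta$. Also fix an open interval $I\subset\R$ containing $0$, possibly depending on $N$. Along the tree, define
\begin{displaymath}
S_k:=\sum_{i<k}\theta_i\av{\calR\rho_i}_i\in\R^m\quad\text{and}\quad b_k:=\sum_{i<k}\theta_i\av{D_{\rho_i}}_i\in\R.
\end{displaymath}
We now specify the free choices. For $k\leq N$, call $B_k$ \emph{active} if $|S_k|<\eta$ and $b_k\in I$.
\begin{itemize}
\item An active ball gets the gain $\theta$, and a profile satisfying \eqref{steer} with $S=S_k$.
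\item The other balls of generation $k\leq N$ get the gain $0$, and any profile.
\item The balls of generation $N+1$ get the gain $\eta$, and any profile.
\end{itemize}
After an inactive ball, $S_k$ and $b_k$ no longer change. Hence
\begin{equation}\label{allActive}
|S_{N+1}|<\eta\text{ and }b_{N+1}\in I\quad\Longrightarrow\quad\theta_1=\dots=\theta_N=\theta.
\end{equation}
Set $\mu':=\mu_{N+1}$, and let $E'$ be the union of the balls in $\calB_{N+1}$. By \eqref{radius}, any non-negative random variable $W=(W_B)_{B\in\calB_{N+1}}$ satisfies
\begin{equation}\label{content}
\sum_{B\in\calB_{N+1}}W_Br_B^s\leq\eta^{-1}\E W.
\end{equation}

\begin{lemma}\label{l:steer}
For $N$ large enough, $\mu'\in\calM$ is a probability measure with
\begin{equation}\label{stage}
\begin{gathered}
\spt\mu'\subset E'\subset(\spt\mu_0)(\eta),\qquad\|\calR\mu'-\calR\mu_0\|_\infty\lesssim\eta,\\
[\mu']_s\leq(1+\eta)\max\{[\mu_0]_s,C_0\}.
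\end{gathered}
\end{equation}
Moreover, $|S_k|\lesssim\eta$ for all $k$, and
\begin{equation}\label{exit}
\Prob(|S_{N+1}|\geq\eta)\lesssim\theta\eta^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
The steps of $S_k$ have size $O(\theta)$, and they are taken only while $|S_k|<\eta$. So $|S_k|\lesssim\eta$. Now \eqref{stage} follows from (T1) and Proposition \ref{p:trees} with $g_1=1$ and $\beta=0$.

Suppose that $B_k$ is active, and write $\xi:=\av{\calR\rho_k}_k$. Since $|\xi|\lesssim1$,
\begin{displaymath}
|S_k+\theta\xi|^4\leq|S_k|^4+4\theta|S_k|^2S_k\cdot\xi+C(\theta^2|S_k|^2+\theta^4).
\end{displaymath}
We have $\E_k\xi=\dr(\rho_k)$ by \eqref{mean}, so \eqref{steer} gives
\begin{displaymath}
\E_k|S_{k+1}|^4-|S_k|^4\leq-4c_0\theta|S_k|^3+C\theta^2|S_k|^2+C\theta^4\leq C'\theta^4.
\end{displaymath}
For inactive balls the left hand side is zero. Thus $\E|S_{N+1}|^4\lesssim N\theta^4=\theta$, and \eqref{exit} follows.
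\end{proof}

\subsection{Making the capacities small}
We use two choices of the interval $I$.

\begin{proposition}\label{p:a}
Let $A:=\theta^{-1/8}$ and $I:=(-A^2,A)$. For $N$ large enough, $E'=F'\cup Z'$, where $F'$ is compact with $\kappa_+(F')\leq\eta$, and $Z'$ is a finite union of balls whose radii satisfy $\sum r_B^s\leq\eta$.
\end{proposition}

\begin{proof}
By \eqref{mean}, the sequence $b_k$ is a martingale with $b_1=0$. For large $N$ its steps are smaller than $1$, so $-A^2-1\leq b_k\leq A+1$. Since $\E b_{N+1}=0$,
\begin{displaymath}
\Prob(b_{N+1}\leq-A^2)\leq(A+1)/A^2.
\end{displaymath}
Next, \eqref{cov} and $V(\rho_k)\gtrsim1$ give $\E_k(b_{k+1}-b_k)^2\gtrsim\theta_k^2$ for large $N$. Consequently,
\begin{displaymath}
N\theta^2\,\Prob(\theta_1=\dots=\theta_N=\theta)\lesssim\E b_{N+1}^2\lesssim A^4.
\end{displaymath}
The probability on the left is therefore $\lesssim\theta^{1/2}$. Combining these estimates with \eqref{allActive} and \eqref{exit}, we find that $\Prob(b_{N+1}<A)\to0$ as $N\to\infty$.

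Let $Z'$ be the union of the balls in $\calB_{N+1}$ with $b_{N+1}<A$, and let $F'$ be the union of the remaining ones. The claim about $Z'$ follows from \eqref{content}. Write $S_k^1$ for the first component of $S_k$. On $F'$, formula \eqref{formula} with $g_1=1$ and $\beta=0$ yields
\begin{displaymath}
\calR_1^\ast\mu'=\calR_1^\ast\mu_0+S_{N+1}^1+b_{N+1}+O(1)\geq A/2
\end{displaymath}
for large $N$. So $\kappa_+(F')\leq2/A$ by Lemma \ref{l:dual}.
\end{proof}

\begin{proposition}\label{p:b}
Let $I:=\R$. For $N$ large enough, $\kappa_+^\ast(E')\leq\eta$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{l:dual} to $\lambda:=\lambda_{N+1}$, defined with $g_1=0$ and $\beta=N^{-1/2}$. The martingale $g_k$ has steps of size $O(\beta)$, so
\begin{displaymath}
\E g_{N+1}^2\lesssim1\quad\text{and}\quad\|\lambda\|\lesssim\E(1+|g_{N+1}|)\lesssim1.
\end{displaymath}
Define
\begin{displaymath}
Y_k:=\sum_{i<k}\theta_i\av{\calR_1[(g_i+\beta u_i)\rho_i]}_i-g_kS_k^1.
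\end{displaymath}
Since $\lambda_0=0$ and $|S_{N+1}|\lesssim1$, formula \eqref{formula} shows that
\begin{equation}\label{lowerY}
\calR_1\lambda\geq Y_{N+1}-C(1+|g_{N+1}|)\quad\text{on }B_{N+1}.
\end{equation}
In the increments of $Y_k$, the terms containing $g_k$ cancel:
\begin{displaymath}
Y_{k+1}-Y_k=\beta\theta_k\big[\av{\calR_1(u_k\rho_k)}_k-\av{u_k}_k\av{\calR_1\rho_k}_k\big]-\beta\av{u_k}_kS_k^1.
\end{displaymath}
In particular $|Y_{k+1}-Y_k|\lesssim\beta$. By \eqref{mean}, \eqref{cov}, \eqref{fubini} and \eqref{u},
\begin{displaymath}
\E_k(Y_{k+1}-Y_k)=\beta\theta_k\Big[\int u_k(\calR_1^\ast\rho_k-\calR_1\rho_k)\,d\rho_k+O(\ve)\Big]\geq\frac{\beta\theta_k}{2}
\end{displaymath}
for large $N$. Let $\zeta:=Y_{N+1}-\sum_{k\leq N}\E_k(Y_{k+1}-Y_k)$. This is a sum of $N$ martingale differences of size $O(\beta)$, so $\E\zeta^2\lesssim1$.

Put $A:=N\beta\theta/2=\theta^{-1/2}/2$. By \eqref{allActive} and \eqref{lowerY}, we have $\calR_1\lambda\geq A-W$ on $B_{N+1}$, where
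\begin{displaymath}
W:=A\chi_{\{|S_{N+1}|\geq\eta\}}+|\zeta|+C(1+|g_{N+1}|).
\end{displaymath}
Now Lemma \ref{l:dual}, \eqref{content} and \eqref{exit} give $\kappa_+^\ast(E')\lesssim\eta^{-1}(\theta^{1/2}+\theta\eta^{-4})$. This tends to zero as $N\to\infty$.
\end{proof}

\subsection{Passing to the limit}\label{ss:limit}

\begin{proof}[Proof of Theorem \ref{mainPlus}]
Start with any probability measure $\mu^0\in\calM$. Given $\mu^{j-1}$ and a number $0<\eta_j\leq2^{-j}$, run the construction of Section \ref{ss:steer} with $\mu_0=\mu^{j-1}$ and $\eta=\eta_j$. Denote the resulting measure and set by $\mu^j$ and $E^j$.

For odd $j$, use Proposition \ref{p:a}, so that $E^j=F^j\cup Z^j$. By Lemma \ref{l:basic}(ii), there is $a_j>0$, smaller than the radii of the balls forming $Z^j$, with $\kappa_+(F^j(a_j))\leq2^{1-j}$. For even $j$, use Proposition \ref{p:b}, and choose $a_j>0$ with $\kappa_+^\ast(E^j(a_j))\leq2^{1-j}$. In both cases, we require of all later parameters that $\eta_i\leq2^{-i}a_j$ for $i>j$.

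Let $\mu$ be a weak limit of a subsequence of $(\mu^j)$, and put $E:=\spt\mu$. By \eqref{stage}, $\mu$ is a probability measure, and $E\subset E^j(a_j)$ for all $j$. Also by \eqref{stage}, the numbers $\|\calR\mu^j\|_\infty$ and $[\mu^j]_s$ stay bounded. So a positive multiple of $\mu$ is admissible, and $\kappa_+(E)>0$. The even indices show that $\kappa_+^\ast(E)=0$.

Let $Z$ be the set of points in $E$ which belong to $Z^j(a_j)$ for infinitely many odd $j$. Each $Z^j(a_j)$ is covered by balls with $\sum r^s\leq2^{s-j}$, so $\calH^s(Z)=0$. Finally,
\begin{displaymath}
E\setminus Z\subset\bigcup_{l\geq1}\ \bigcap_{j\geq l,\ j\text{ odd}}F^j(a_j).
\end{displaymath}
Each of the intersections is compact and has vanishing $\kappa_+$. An appeal to Lemma \ref{l:basic}(iii) finishes the proof.
\end{proof}

\section{Riesz transforms on Cantor trees}\label{s:trees}

We now prove Proposition \ref{p:trees}. The point is that passing from one generation to the next changes the Riesz transform very little, except for the effect of each new ball on its own halo.

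\begin{lemma}\label{l:oneScale}
Let $h,M>0$, and let $p_1,\dots,p_J\in\G$ have mutual distances at least $h$. Let $\alpha_j,\alpha_j'\in\calM$ satisfy $\alpha_j(\G)=\alpha_j'(\G)$. Assume that $\alpha_j$ is supported in $B(p_j,h)$, with density at most $M$ in absolute value, and that $\alpha_j'$ is supported in $B(p_j,h/6)$, with $\|\alpha_j'\|\leq Mh^Q$. Then, everywhere in $\G$,
\begin{displaymath}
\Big|\sum_j\calR^\sharp(\alpha_j'-\alpha_j)-\sum_j\chi_{B(p_j,h/3)}\calR^\sharp\alpha_j'\Big|\lesssim Mh\log(2+J).
\end{displaymath}
\end{lemma}

\begin{proof}
Fix $p\in\G$. For $i\geq1$, the number of points $p_j$ in $B(p,2^ih)$ is $\lesssim\min\{2^{iQ},J\}$. If $d(p,p_j)>2h$, then \eqref{CZ} and the equality of the masses give
\begin{displaymath}
|\calR^\sharp(\alpha_j'-\alpha_j)(p)|\lesssim Mh^{Q+1}d(p,p_j)^{-Q}.
\end{displaymath}
The sum of these terms is
\begin{displaymath}
\lesssim Mh\sum_{i\geq1}2^{-iQ}\min\{2^{iQ},J\}\lesssim Mh\log(2+J).
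\end{displaymath}
There are $\lesssim1$ other indices $j$. For each of them,
\begin{displaymath}
|\calR^\sharp\alpha_j(p)|\lesssim M\int_{B(p,3h)}d(p,q)^{1-Q}\,dq\lesssim Mh.
\end{displaymath}
If $p\notin B(p_j,h/3)$, then also $|\calR^\sharp\alpha_j'(p)|\lesssim Mh^Qh^{1-Q}=Mh$. If $p\in B(p_j,h/3)$, the term $\calR^\sharp\alpha_j'(p)$ cancels.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:trees}]
Let $B\in\calB_i$. By \eqref{u} and the definition of $g_B$, the measures $\lambda_B$ and $\lambda_{i-1}|_{C_B}$ both have total mass $m_Bg_B$. Apply Lemma \ref{l:oneScale} to these pairs, with $h=h_i$. Since $|g_B|\lesssim N$, the constant $M$ can be chosen in terms of $N$ and the density of $\mu_{i-1}$, independently of $h_i$, $g_1$, $\beta$ and the free choices in generation $i$. Also $J\leq Ch_i^{-Q}$, with $C$ depending only on $\spt\mu_{i-1}$. So, if $h_i$ is small enough,
\begin{displaymath}
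\Big\|\calR^\sharp(\lambda_i-\lambda_{i-1})-\sum_{B\in\calB_i}\chi_{H_B}\calR^\sharp\lambda_B\Big\|_\infty\leq\ve.
\end{displaymath}
This is the first of the two extra requirements on $h_i$. Summing over $i$, we obtain
\begin{equation}\label{telescope}
\calR^\sharp(\lambda_{N+1}-\lambda_0)(p)=\sum_{i\leq k}\calR^\sharp\lambda_{B_i}(p)+O(N\ve),
\end{equation}
where the sum is empty if $p$ lies in no halo. By left-invariance, homogeneity and \eqref{radius},
\begin{displaymath}
\calR^\sharp\lambda_{B_i}(p)=(\theta_i+\ve)\,\calR^\sharp[(g_i+\beta u_i)\rho_i](\tau_{B_i}^{-1}(p)).
\end{displaymath}
For $i=k$, this has size $\lesssim\theta_k(1+|g_k|)+N\ve$. For $i<k$, both $p$ and the cell $C_{B_{i+1}}$ lie in $B(p_{B_{i+1}},h_{i+1})$. So (T2) and $|g_i|\lesssim N$ give
\begin{displaymath}
\calR^\sharp\lambda_{B_i}(p)=\theta_i\av{\calR^\sharp[(g_i+\beta u_i)\rho_i]}_i+O(N\ve).
\end{displaymath}
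Insert these estimates into \eqref{telescope}, and recall that $N^2\ve\leq1/N$. This proves the claims about $\calR^\sharp$.

For \eqref{growth}, it suffices to show that
\begin{displaymath}
[\mu_k]_s\leq\max\{(1+\ve)^s[\mu_{k-1}]_s,C_0\},\qquad1\leq k\leq N+1.
\end{displaymath}
Write $h:=h_k$. If $B\in\calB_k$ meets $B(p,r)$, then $C_B\subset B(p,r+2h)$. Hence
\begin{equation}\label{enlarge}
\mu_k(B(p,r))\leq\mu_{k-1}(B(p,r+2h)).
\end{equation}
For $r\geq2h/\ve$, the right hand side is at most $(1+\ve)^s[\mu_{k-1}]_sr^s$. For $h/10\leq r<2h/\ve$, it is at most $Cr^Q\leq C(2h/\ve)r^s$, with $C$ depending on the density of $\mu_{k-1}$. This is at most $r^s$ if $h$ is small, which is the second extra requirement. Finally, if $r<h/10$, then $B(p,r)$ meets at most one ball $B\in\calB_k$, and
\begin{displaymath}
\mu_B(B(p,r))\lesssim m_B\min\{1,(r/r_B)^Q\}\leq m_B(r/r_B)^s\leq2r^s.\qedhere
\end{displaymath}
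\end{proof}

\section{Slow rotations and bi-Lipschitz images}\label{s:bilip}

In this section $\G=\He^n$, with coordinates $(z,t)=(x,y,t)\in\R^n\times\R^n\times\R$ and horizontal frame
\begin{displaymath}
X_i=\partial_{x_i}-\tfrac{y_i}{2}\partial_t,\qquad Y_i=\partial_{y_i}+\tfrac{x_i}{2}\partial_t.
\end{displaymath}
Thus $[X_i,Y_i]=\partial_t$ and $\sigma(z,t)=(-z,t)$. We prove the following form of Theorem \ref{mainBilip}.

\begin{thm}\label{bilipPlus}
For every $L>1$, there exist a compact set $E\subset\He^n$ and an $L$-bi-Lipschitz homeomorphism $\Phi$ of $\He^n$ with $\kappa_+(E)>0=\kappa_+(\Phi(E))$.
\end{thm}

The map $\Phi$ will turn the balls of a Cantor tree so that all the drifts point into one half-space. To do this with little distortion, we use flows of contact vector fields, as in Kor\'anyi and Reimann \cite{KR}.

\begin{lemma}\label{l:twist}
For every $L>1$, there is a diffeomorphism $\Upsilon$ of $\He^n$ which equals $\sigma$ on $B(\mathbf 0,2)$, equals the identity outside a compact set, preserves the horizontal distribution, and changes the lengths of horizontal vectors by factors in $[1/L,L]$.
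\end{lemma}

\begin{proof}
For a smooth function $f$, let
\begin{displaymath}
V_f:=\sum_i[(Y_if)X_i-(X_if)Y_i]+f\partial_t.
\end{displaymath}
If $P$ is one of the fields $X_j,Y_j$, the $\partial_t$-terms in the bracket $[V_f,P]$ cancel, and
\begin{equation}\label{bracket}
[V_f,P]=-\sum_i[(PY_if)X_i-(PX_if)Y_i].
\end{equation}
So the flow of $V_f$ preserves the horizontal distribution. The frame coefficients $\xi$ of a horizontal vector carried by the flow satisfy $\dot\xi=-\mathbf a_f\xi$, where $\mathbf a_f$ is the matrix of $P\mapsto[V_f,P]$ in the frame.

For $f_0:=|z|^2/2$, we have $V_{f_0}=\sum_i(y_i\partial_{x_i}-x_i\partial_{y_i})$. Its flow consists of rotations, and equals $\sigma$ at time $\pi$. The matrix $\mathbf a_{f_0}$ is skew-symmetric, since $[V_{f_0},X_j]=Y_j$ and $[V_{f_0},Y_j]=-X_j$.

Let $\varrho:=(|z|^4+16t^2)^{1/4}$. Fix a smooth function $\psi$ on $\R$ with $\psi=1$ on $(-\infty,1]$ and $\psi=0$ on $[2,\infty)$. For large $\Lambda$, put $f:=\psi(\Lambda^{-1}\log\varrho)f_0$, a smooth function with compact support. Horizontal derivatives of $\log\varrho$ of order $k\geq1$ are homogeneous of degree $-k$, and $f_0$ is homogeneous of degree $2$. So \eqref{bracket} gives
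\begin{displaymath}
\mathbf a_f=\psi(\Lambda^{-1}\log\varrho)\,\mathbf a_{f_0}+O(1/\Lambda).
\end{displaymath}
Therefore the flow $\Upsilon$ of $V_f$ at time $\pi$ changes horizontal lengths by factors $e^{O(1/\Lambda)}$. Rotations preserve $\varrho$, so $\Upsilon=\sigma$ on $\{\varrho\leq e^\Lambda\}$. It remains to take $\Lambda$ large.
\end{proof}

Call a map \emph{rigid} if it has the form $p\mapsto q\cdot p$ or $p\mapsto q\cdot\sigma(p)$. Rigid maps form a group of isometries. A map is \emph{locally rigid on $F$} if it agrees with a rigid map near each point of $F$.

\begin{proposition}\label{p:c}
Let $\mu_0\in\calM$ be a probability measure, let $0<\eta<1$, and let $\Phi_0$ be a bi-Lipschitz homeomorphism of $\He^n$ which is locally rigid on $\spt\mu_0$. There exist $\mu'$ and $E'$ as in \eqref{stage}, and a $(1+\eta)$-bi-Lipschitz homeomorphism $\Psi$ moving points by at most $\eta$, such that $\Phi':=\Phi_0\circ\Psi$ is locally rigid on $E'$ and $\kappa_+(\Phi'(E'))\leq\eta$.
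\end{proposition}

\begin{proof}
Choose a unit vector $e\in\R^{2n}$ and $c_1>0$ such that $|e\cdot\dr(\rho)|\geq c_1$ for all $\rho\in\calP$. Given $N$, take $\Upsilon$ from Lemma \ref{l:twist} with $L=(1+\eta)^{1/(N+1)}$. Then take $\ve\leq N^{-3}$ so small that $\Upsilon$ is the identity outside $B(\mathbf 0,1/(4\ve))$. We run the construction of Section \ref{ss:steer} with $I=\R$. Simultaneously, we define maps $\Phi_k=\Phi_{k-1}\circ\Psi_k$, rigid on $2B$ for each $B\in\calB_k$, and a second Cantor tree, over $\tilde\mu_0:=(\Phi_0)_\#\mu_0\in\calM$.

Suppose that generation $k-1$ of both trees has been built, and that $\Phi_{k-1}$ maps the measures of the first onto those of the second. Take $h_k$ small enough for both trees. Take it also so small that $\Phi_{k-1}$ is rigid on $B(p,L_{k-1}h_k)$ for all $p\in\spt\mu_{k-1}$, where $L_{k-1}$ is its bi-Lipschitz constant. Then $\Phi_{k-1}$ maps the centres and cells of generation $k$ to a legitimate choice of centres and cells for the second tree. For $B\in\calB_k$, let $\tilde B$ be the ball centred at $\Phi_{k-1}(p_B)$, with the same mass, gain and radius as $B$.

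Let $\Psi_k$ be the identity outside the halos of generation $k$. On $H_B$, let it be either the identity or $\tau_B\circ\Upsilon\circ\tau_B^{-1}$; the latter map is the identity outside $B(p_B,h_k/4)$, by (T1). On $B(\mathbf 0,2)$, one of the two options gives $\Phi_k\circ\tau_B=\tau_{\tilde B}$, and the other gives $\Phi_k\circ\tau_B=\tau_{\tilde B}\circ\sigma$. Hence
\begin{displaymath}
(\Phi_k)_\#\mu_B=m_B(\tau_{\tilde B})_\#\tilde\rho_B,
\end{displaymath}
where we may choose $\tilde\rho_B$ to be $\rho_B$ or $\sigma_\#\rho_B$. By \eqref{flip}, we can arrange that $e\cdot\dr(\tilde\rho_B)\geq c_1$. We take $\tilde\rho_B$ as the profile of $\tilde B$, and this completes generation $k$.

The halos of one generation are disjoint, so each $\Psi_k$ changes lengths of horizontal curves by a factor at most $L$. Thus $\Psi:=\Psi_1\circ\dots\circ\Psi_{N+1}$ is $(1+\eta)$-bi-Lipschitz. It preserves each halo of the first generation and fixes all other points, so it moves points by at most $h_1\leq\eta$. The map $\Phi'=\Phi_{N+1}$ is locally rigid on $E'$, and $\Phi'(E')$ is the union of the last generation of the second tree.

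The two trees define the same probability space. Let $\tilde\mu':=\Phi'_\#\mu'$. By \eqref{formula}, with the averages taken in the second tree,
\begin{displaymath}
e\cdot\calR^\ast\tilde\mu'=e\cdot\calR^\ast\tilde\mu_0+\sum_{k\leq N}\theta_k\av{e\cdot\calR^\ast\tilde\rho_k}_k+O(1)\quad\text{on }\tilde B_{N+1}.
\end{displaymath}
The $k$th summand has size $O(\theta)$ and conditional expectation at least $c_1\theta_k$. So the sum is at least $c_1\sum_{k\leq N}\theta_k-|\zeta|$, where $\E\zeta^2\lesssim N\theta^2=\theta^{-1}$. Put $A:=c_1N\theta=c_1\theta^{-2}$. By \eqref{allActive}, we have $e\cdot\calR^\ast\tilde\mu'\geq A-W$ on $\tilde B_{N+1}$, with
\begin{displaymath}
W:=A\chi_{\{|S_{N+1}|\geq\eta\}}+|\zeta|+\|\calR^\ast\tilde\mu_0\|_\infty+C.
\end{displaymath}
By \eqref{exit}, $\E W/A\to0$ as $N\to\infty$. Lemma \ref{l:dual} and \eqref{content} now show that $\kappa_+(\Phi'(E'))\to0$.
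\end{proof}

\begin{proof}[Proof of Theorem \ref{bilipPlus}]
We may assume $L\leq2$. Start with a probability measure $\mu^0\in\calM$ and $\Phi^0=\mathrm{id}$. Apply Proposition \ref{p:c} repeatedly, with parameters $\eta_j\leq2^{-j}\log L$, to obtain $\mu^j$, $E^j$ and $\Phi^j=\Phi^{j-1}\circ\Psi^j$. After step $j$, choose $a_j>0$ so that the closed $4a_j$-neighbourhood of $\Phi^j(E^j)$ has capacity $\kappa_+$ at most $2^{1-j}$. Require that $\eta_i\leq2^{-i}a_j$ for $i>j$.

The maps $\Phi^j$ are $L$-bi-Lipschitz, and both they and their inverses converge uniformly. So the limit $\Phi$ is an $L$-bi-Lipschitz homeomorphism, within distance $2a_j$ of $\Phi^j$. As in Section \ref{ss:limit}, the support $E$ of a weak limit of the measures $\mu^j$ satisfies $\kappa_+(E)>0$ and $E\subset E^j(a_j)$. Therefore $\Phi(E)$ lies within distance $4a_j$ of $\Phi^j(E^j)$ for every $j$, and $\kappa_+(\Phi(E))=0$.
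\end{proof}

\section{Superharmonic majorants, and removability}\label{s:rem}

From now on, $\G$ is any group of type (C) or (P). We first prove Theorem \ref{mainPos}, which we repeat here.

\begin{thm}\label{mainPos2}
For all compact sets $E\subset\G$ we have $\kappa(E)\sim\kappa_+(E)$, and $E$ is removable if and only if $\kappa_+(E)=0$.
\end{thm}

We begin with two standard observations. Potentials are identified with their continuous representatives, when these exist.

\begin{lemma}\label{l:lip}
Let $\mu$ be a compactly supported positive measure. If $\mu$ is admissible, then $U\mu$ is $C$-Lipschitz. If $U\mu$ is $1$-Lipschitz, then $\mu/C$ is admissible. Here $C=C(\G)$.
\end{lemma}

\begin{proof}
Let $\mu$ be admissible. The growth condition makes $U\mu$ continuous, and $|\nabla U\mu|\leq1$. In case (C) this implies that $U\mu$ is Lipschitz. In case (P) it remains to compare the values at $p=(x,t)$ and $p'=(x,t+r^2)$. Since $\Gamma$ and $\partial_t\Gamma$ are homogeneous of degrees $1-s$ and $-1-s$,
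\begin{displaymath}
|U\mu(p)-U\mu(p')|\lesssim\int_{B(p,2r)}\big[d(p,q)^{1-s}+d(p',q)^{1-s}\big]\,d\mu(q)+\int_{\G\setminus B(p,2r)}\frac{r^2\,d\mu(q)}{d(p,q)^{s+1}}.
\end{displaymath}
Both terms are $\lesssim r$, because $[\mu]_s\leq1$.

Conversely, let $U\mu$ be $1$-Lipschitz. Then $|\calR\mu|\leq1$ almost everywhere. Take a smooth function $\varphi$ with $\chi_{B(p,r)}\leq\varphi\leq\chi_{B(p,2r)}$ and $|\calL^\ast\varphi|\lesssim r^{-2}$, where $\calL^\ast$ is the formal adjoint. Then
\begin{displaymath}
\mu(B(p,r))\leq\int[U\mu(q)-U\mu(p)]\,\calL^\ast\varphi(q)\,dq\lesssim r^s.\qedhere
\end{displaymath}
\end{proof}

\begin{lemma}\label{l:local}
Let $u$ be Lipschitz on an open set $\Omega$. Assume that $\calL u=\nu+w$, where $\nu$ is a distribution with compact support in $\Omega$, and $w$ is a bounded function. Then $U\nu$ is Lipschitz on $\G$.
\end{lemma}

\begin{proof}
Take $\varphi\in C_c^\infty(\Omega)$ equal to $1$ near $\spt\nu$. Then $\calL(\varphi u)=\nu+w'$, where
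\begin{displaymath}
w'=\varphi w+u\calL\varphi-2\nabla\varphi\cdot\nabla u\in\calM.
\end{displaymath}
So $U\nu=\varphi u-Uw'$. The positive and negative parts of $w'$ are multiples of admissible measures, and Lemma \ref{l:lip} applies to them.
\end{proof}

In both cases (C) and (P), we call solutions of $\calL u=0$ \emph{harmonic}, and we call a continuous function $w$ \emph{superharmonic} if $\calL w\geq0$ as a distribution. We need the following classical facts; see \cite[Chapters 5--8]{BLU} for (C), and \cite{CC,W} for (P).
\begin{itemize}
\item The weak maximum principle holds in bounded open sets.
\item The \emph{regular} sets form a basis of the topology. These are the bounded open sets $O$ in which the Dirichlet problem is solvable for all continuous boundary values. For $w$ continuous, $P_Ow$ denotes the continuous function which is harmonic in $O$ and equals $w$ elsewhere.
\item A continuous function $w$ is superharmonic if and only if $P_Ow\leq w$ for all regular $O$. In that case $P_Ow$ is superharmonic too.
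\item In case (C), harmonic functions satisfy Harnack's inequality and interior gradient estimates, in scale invariant form.
\end{itemize}

\begin{proposition}\label{p:majorant}
Let $\nu$ be a real distribution supported on a compact set $E$, and assume that $f:=U\nu$ is $1$-Lipschitz. Then there is a positive measure $\mu$ supported on $E$ such that $U\mu\geq f$, $\mu(E)\geq\langle\nu,1\rangle$, and $U\mu$ is $C$-Lipschitz with $C=C(\G)$. If $\G$ is commutative, one can take $C=1$.
\end{proposition}

\begin{proof}
By homogeneity, $r^{Q-2}\Gamma(q^{-1}\cdot\delta_rp)=\Gamma((\delta_{1/r}q)^{-1}\cdot p)$. As $r\to\infty$, this function of $q$ converges to the constant $\Gamma(p)$, locally uniformly with all derivatives. Hence
\begin{equation}\label{asymptotic}
r^{Q-2}U\nu(\delta_rp)\to\langle\nu,1\rangle\Gamma(p),\quad\text{uniformly for }\|p\|=1.
\end{equation}
In particular, $f$ tends to zero at infinity. Let $\calW$ be the family of continuous superharmonic functions $w$ on $\G$ with $w\geq\max\{f,0\}$. It contains large constants. Define
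\begin{displaymath}
v:=\inf\{w:w\in\calW\}.
\end{displaymath}

We first check that $v\in\calW$. For $q\in\G$, let $\omega(q):=\sup_p|f(q\cdot p)-f(p)|=\omega(q^{-1})$. Since $f$ is continuous and vanishes at infinity, $\omega(q)\to0$ as $q\to\mathbf 0$. If $w\in\calW$, then the function $p\mapsto w(q\cdot p)+\omega(q)$ is in $\calW$, by left-invariance. It follows that
\begin{equation}\label{modulus}
|v(q\cdot p)-v(p)|\leq\omega(q),\qquad p,q\in\G.
\end{equation}
So $v$ is continuous. It is superharmonic, since $P_Ov\leq P_Ow\leq w$ for all $w\in\calW$ and all regular $O$.

Next, $v$ is harmonic outside the compact set
\begin{displaymath}
F:=E\cap\{v=f\}.
\end{displaymath}
Indeed, a point outside $F$ has a regular neighbourhood $O$ such that either $\overline O\cap E=\emptyset$, or $\min_{\overline O}v\geq\max_{\overline O}f$. In both cases $P_Ov\geq\max\{f,0\}$ by the maximum principle. Thus $P_Ov\in\calW$, and the minimality of $v$ forces $P_Ov=v$. So $\mu:=\calL v$ is a positive measure supported on $F$.

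Given $a>0$, let $\ell$ be Lebesgue measure on a ball whose interior contains the compact set $\{f\geq a\}$. Then $U\ell>0$ on this set, so $a+MU\ell\in\calW$ for large $M$. Since $a$ is arbitrary, $v$ tends to zero at infinity. The function $v-U\mu$ is harmonic in $\G$ and tends to zero at infinity, so $v=U\mu$. Applying \eqref{asymptotic} to both $\nu$ and $\mu$, at a point with $\Gamma(p)>0$, we infer from $v\geq f$ that $\mu(E)\geq\langle\nu,1\rangle$.

It remains to prove the Lipschitz bound. If $\G$ is commutative, and in particular in case (P), then $\omega(q)\leq\|q\|$, and \eqref{modulus} says that $v$ is $1$-Lipschitz. So consider case (C). If $F=\emptyset$, then $v=0$. Otherwise, we claim that
\begin{equation}\label{contact}
|v(q)-v(p)|\lesssim d(p,q),\qquad p\in F,\ q\in\G.
\end{equation}
By dilating a regular neighbourhood of $\mathbf 0$, we find a regular set $O_0$ with $B(\mathbf 0,2)\subset O_0\subset B(\mathbf 0,\Lambda)$ for some $\Lambda=\Lambda(\G)$. Fix $p\in F$ and $r>0$, and put
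\begin{displaymath}
O:=p\cdot\delta_r(O_0),\qquad w:=v-v(p)+\Lambda r.
\end{displaymath}
Recall that $v\geq f$, with equality on $F$, and that $f$ is $1$-Lipschitz. Hence $w\geq0$ on $\overline O$, and $w\leq2\Lambda r$ on $F\cap\overline O$. The function $P_Ow$ is non-negative and harmonic in $O$, with $P_Ow(p)\leq w(p)=\Lambda r$. By Harnack's inequality, $P_Ow\lesssim r$ on $B(p,r)$. The difference $w-P_Ow$ is harmonic in $O\setminus F$, vanishes on $\partial O$, and is at most $2\Lambda r$ on $F\cap O$. By the maximum principle, it is at most $2\Lambda r$ in $O$. So $0\leq w\lesssim r$ on $B(p,r)$, which proves \eqref{contact}.

Finally, take $q,q'\in\G$. Let $p\in F$ be closest to $q$, and write $r:=d(p,q)$. If $d(q,q')\geq r/2$, two applications of \eqref{contact} give $|v(q)-v(q')|\lesssim d(q,q')$. Otherwise, $v-v(p)$ is harmonic and of size $O(r)$ in the open ball of radius $r$ around $q$. Then $|\nabla v|\lesssim1$ on $B(q,r/2)$, and we integrate along a geodesic from $q$ to $q'$.
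\end{proof}

\begin{proof}[Proof of Theorem \ref{mainPos2}]
Lemma \ref{l:lip} shows that $\kappa_+(E)\lesssim\kappa(E)$, and that $E$ is non-removable if $\kappa_+(E)>0$. Proposition \ref{p:majorant}, applied to $\pm\nu$, and Lemma \ref{l:lip} give $\kappa(E)\lesssim\kappa_+(E)$.

If $E$ is non-removable, Lemma \ref{l:local} provides a distribution $\nu\neq0$ on $E$ with Lipschitz potential. After multiplying by a constant, $U\nu$ is $1$-Lipschitz and positive somewhere. The measure $\mu$ from Proposition \ref{p:majorant} is then non-zero, since $U\mu\geq U\nu$. So $\kappa_+(E)>0$.
\end{proof}

\begin{remark}
For $\G=\R^n$, $n\geq3$, Theorem \ref{mainPos2} is Volberg's theorem (I). In that case Proposition \ref{p:majorant} gives a little more: the supremum in \eqref{kappa} is unchanged if it is restricted to positive measures.
\end{remark}

Theorem \ref{mainBilip} follows from Theorems \ref{bilipPlus} and \ref{mainPos2}. Theorem \ref{main} needs a further argument for groups which are not reduced.

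\begin{proof}[Proof of Theorem \ref{main}]
If $\G$ is reduced, Theorems \ref{mainPlus} and \ref{mainPos2} provide $E$ and $Z$. Otherwise, split $V_1$ into the subspace of central vectors and its orthogonal complement. This gives $\G=\R^k\times\G'$, where $\G'$ is a reduced Carnot group of homogeneous dimension $Q-k\geq4$. The metric is the product metric, and $\calL=-\Delta_x+\calL'$ in coordinates $(x,y)\in\R^k\times\G'$. Let $E',Z'\subset\G'$ be the sets already found in $\G'$, and put
\begin{displaymath}
E:=[0,1]^k\times E',\qquad Z:=[0,1]^k\times Z'.
\end{displaymath}
The product of $[0,1]^k$ with a ball of radius $r\leq1$ is covered by $\lesssim r^{-k}$ balls of radius $2r$. Hence $\calH^{Q-1}(Z)=0$.

Let $\mu'\neq0$ be an admissible measure on $E'$, and let $f$ be its potential in $\G'$, a bounded Lipschitz function. Take a non-zero $\varphi\in C_c^\infty((0,1)^k)$. The function $u(x,y):=\varphi(x)f(y)$ is Lipschitz, and $\calL u$ differs from $(\varphi\,dx)\times\mu'$ by a bounded function. By Lemma \ref{l:local}, this measure has a Lipschitz potential. So $E$ is non-removable.

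Suppose that some compact set $F\subset E\setminus Z$ is non-removable. By Theorem \ref{mainPos2}, it carries an admissible measure $\nu\neq0$. Let $\nu'$ be the projection of $\nu$ to $\G'$, and take $\psi\in C_c^\infty(\R^k)$ equal to $1$ on $[0,1]^k$. The function $u'(y):=\int\psi(x)U\nu(x,y)\,dx$ is Lipschitz on $\G'$, and
\begin{displaymath}
\calL'u'=\nu'+\int\Delta\psi(x)\,U\nu(x,\cdot)\,dx.
\end{displaymath}
The last term is bounded, so $\nu'\neq0$ has a Lipschitz potential by Lemma \ref{l:local}. But $\nu'$ is supported on a compact subset of $E'\setminus Z'$, which is removable. This contradiction proves the first statement of the theorem in all cases.

We turn to the second statement. By Theorem \ref{mainPos2}, $\kappa(E)>0$. Given $\ve>0$, cover $Z$ by open balls with $\sum r_i^s<\ve$, and let $O$ be their union. The compact set $F:=E\setminus O$ has $\kappa_+(F)=0$. By Lemma \ref{l:basic}(ii), $\kappa_+(F(a))<\ve$ for some $a>0$. Put
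\begin{displaymath}
E_1:=E\cap F(a),\qquad E_2:=\{p\in E:\dist(p,F)\geq a\}.
\end{displaymath}
These sets are compact, and their union is $E$. Since $E_2\subset O$, Lemma \ref{l:basic}(i) gives $\kappa_+(E_2)<\ve$. So $\kappa(E_1)+\kappa(E_2)\lesssim\ve$ by Theorem \ref{mainPos2}, and the proof is complete.
\end{proof}

Corollary \ref{cor1} combines Theorem \ref{main} with Volberg's semiadditivity theorem in $\R^n$ \cite{V}. For Corollary \ref{cor2}, we recall the definitions from \cite{MPT}. In case (P), $\gamma_\Theta(E)$ is the supremum of $|\langle\nu,1\rangle|$ over distributions $\nu$ supported on $E$ such that $|\nabla U\nu|\leq1$ and $\partial_t^{1/2}U\nu$ has parabolic BMO norm at most $1$. Restricting to positive measures gives $\gamma_{\Theta,+}(E)$. Finally, $\tilde\gamma_{\Theta,+}(E)$ is the supremum of $\nu(E)$ over the admissible measures on $E$ which also satisfy $\|\calR^\ast\nu\|_\infty\leq1$.

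\begin{proof}[Proof of Corollary \ref{cor2}]
We use three known facts. First, the potentials allowed in the definition of $\gamma_\Theta$ are $C$-Lipschitz in the parabolic metric; this estimate of Hofmann and Lewis is recalled in \cite[Section 3]{MPT}. Second, if $\nu$ is admissible, then $\partial_t^{1/2}U\nu$ has parabolic BMO norm $\lesssim1$ \cite[Section 4]{MPT}. Together with Theorem \ref{mainPos2}, these give
\begin{displaymath}
\gamma_\Theta\lesssim\kappa\lesssim\kappa_+\lesssim\gamma_{\Theta,+}\leq\gamma_\Theta.
\end{displaymath}
So the four capacities are comparable, and by Theorem \ref{main} none of them is semiadditive. Third, the sets called Lipschitz caloric removable in \cite{MPT} are exactly the compact null sets of $\gamma_\Theta$ \cite[Theorem 5.3]{MPT}. Thus their notion of removability agrees with the one used here.

The adjoint heat equation has the fundamental solution $\Gamma(x,-t)$, whose spatial gradient is $K(x,-t)=-K(-x,-t)$ by \eqref{horiz}. Its Riesz transform is therefore $-\calR^\ast$. Reflecting time in Theorem \ref{mainPos2}, we see that a compact set is removable for the adjoint equation if and only if it is a null set of $\kappa_+^\ast$. The set $E$ from Theorem \ref{mainPlus} satisfies
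\begin{displaymath}
\tilde\gamma_{\Theta,+}(E)\leq\kappa_+^\ast(E)=0<\kappa_+(E)\lesssim\gamma_\Theta(E),
\end{displaymath}
so it has all the required properties.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLU} A. Bonfiglioli, E. Lanconelli and F. Uguzzoni, \emph{Stratified Lie groups and potential theory for their sub-Laplacians}, Springer, 2007.

\bibitem{Bo} Z. Boone, Capacities characterizing removable sets for various function spaces in Carnot groups, arXiv:2512.17167.

\bibitem{CK} L. A. Caffarelli and D. Kinderlehrer, Potential methods in variational inequalities, \emph{J. Analyse Math.} 37 (1980), 285--295.

\bibitem{CFO} V. Chousionis, K. F\"assler and T. Orponen, Boundedness of singular integrals on $C^{1,\alpha}$ intrinsic graphs in the Heisenberg group, \emph{Adv. Math.} 354 (2019), 106745.

\bibitem{CLY} V. Chousionis, S. Li and R. Young, The Riesz transform on intrinsic Lipschitz graphs in the Heisenberg group, arXiv:2207.03013.

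\bibitem{CMT} V. Chousionis, V. Magnani and J. T. Tyson, Removable sets for Lipschitz harmonic functions on Carnot groups, arXiv:1310.5827.

\bibitem{CM} V. Chousionis and P. Mattila, Singular integrals on self-similar sets and removability for Lipschitz harmonic functions in Heisenberg groups, \emph{J. Reine Angew. Math.} 691 (2014), 29--60.

\bibitem{CC} C. Constantinescu and A. Cornea, \emph{Potential theory on harmonic spaces}, Springer, 1972.

\bibitem{DT} D. D\k{a}browski and X. Tolsa, The measures with $L^2$-bounded Riesz transform and the Painlev\'e problem, arXiv:2402.08615.

\bibitem{FO} K. F\"assler and T. Orponen, Riesz transform and vertical oscillation in the Heisenberg group, arXiv:1810.13122.

\bibitem{Frac} \emph{Fractional caloric capacities: equality and subadditivity}, preprint, arXiv:2612.16295.

\bibitem{HMP} J. Hern\'andez, J. Mateu and L. Prat, On the semi-additivity of the $1/2$-symmetric caloric capacity, arXiv:2405.01195.

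\bibitem{JN} B. Jaye and F. Nazarov, Three revolutions in the kernel are worse than one, \emph{Int. Math. Res. Not.} (2018).

\bibitem{KR} A. Kor\'anyi and H. M. Reimann, Foundations for the theory of quasiconformal mappings on the Heisenberg group, \emph{Adv. Math.} 111 (1995), 1--87.

\bibitem{MPT} J. Mateu, L. Prat and X. Tolsa, Removable singularities for Lipschitz caloric functions in time varying domains, arXiv:2005.03397.

\bibitem{MT} J. Mateu and X. Tolsa, Riesz transforms and harmonic $\mathrm{Lip}_1$-capacity in Cantor sets, \emph{Proc. London Math. Soc.} 89 (2004), 676--696.

\bibitem{MP} P. Mattila and P. V. Paramonov, On geometric properties of harmonic $\mathrm{Lip}_1$-capacity, \emph{Pacific J. Math.} 171 (1995), 469--491.

\bibitem{T1} X. Tolsa, Painlev\'e's problem and the semiadditivity of analytic capacity, \emph{Acta Math.} 190 (2003), 105--149.

\bibitem{T2} X. Tolsa, Bilipschitz maps, analytic capacity, and the Cauchy integral, \emph{Ann. of Math.} 162 (2005), 1243--1304.

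\bibitem{V} A. Volberg, \emph{Calder\'on--Zygmund capacities and operators on nonhomogeneous spaces}, CBMS Regional Conference Series in Mathematics 100, Amer. Math. Soc., 2003.

\bibitem{W} N. A. Watson, \emph{Introduction to heat potential theory}, Mathematical Surveys and Monographs 182, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
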